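\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\NN}{\mathcal N}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ee}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\n}[1]{\|#1\|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Energy-critical NLS on solid cylinders]{Global well-posedness for the energy-critical nonlinear Schr\"odinger equation on solid cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
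We study the defocusing quintic Schr\"odinger equation with Dirichlet conditions in a cylinder $(0,\pi)\times\Omega\subset\R^3$. When $\Omega$ is bounded with $C^1$ boundary, we prove global well-posedness in the energy space for data of any size and without symmetry. For small energy we prove the same for every open set $\Omega\subset\R^2$, with a threshold independent of $\Omega$.

\smallskip\noindent
\textbf{Keywords}: NLS, energy-critical, bounded domain, Strichartz estimates, capacity

\noindent
\textit{Mathematics Subject Classification (2020):} 35Q55, 35B45, 31A15
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be open, and let $X$ be $(0,\pi)\times\Omega$ or $\T\times\Omega$, where $\T=\R/2\pi\mathbb Z$. This paper concerns the Dirichlet problem for the nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
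\begin{cases}
(i\partial_t+\Delta)u=|u|^4u &\text{in }\R\times X,\\
u=0&\text{on }\R\times\partial X,\\
u(0)=u_0\in H^1_0(X).
\end{cases}
\end{equation}
Cylinders of any other length reduce to these by a dilation.

\subsection{Setup of NLS}
The mass and the energy
\[
\int_X|u|^2,\qquad \int_X\tfrac12|\nabla u|^2+\tfrac16|u|^6
\]
are formally conserved. We write $\E(u)$ for the mass plus twice the energy. The scaling $u\mapsto K^{1/2}u(K^2t,Kz)$ preserves both the equation and the energy, so \eqref{NLS} is \emph{energy-critical}. Conservation laws therefore do not rule out concentration at a point. In a bounded domain there is a second difficulty: reflected waves may refocus many times, and the usual Strichartz estimates lose derivatives.

\subsection{History and related works}

\subsubsection{Spaces without boundary}
Global well-posedness on $\R^3$ is due to Bourgain \cite{B99} for radial data and to Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} in general. Small data were treated on $\T^3$ by Herr--Tataru--Tzvetkov \cite{HTT}, on Zoll manifolds by Herr \cite{He}, and on $\mathbb S\times\mathbb S^2$ by Herr--Strunk \cite{HS}. Ionescu--Pausader--Staffilani \cite{IPS} and Ionescu--Pausader \cite{IP} reached large data on $\mathbb H^3$ and $\T^3$ by comparing concentrated solutions with Euclidean ones. Pausader--Tzvetkov--Wang \cite{PTW} did so on $\mathbb S^3$. The compact examples all depend on precise knowledge of the spectrum.

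For mass-critical equations on tori, Herr--Kwak \cite{HK1,HK2} found that lossless estimates on time intervals of length $1/\log(\text{frequency})$ suffice for global existence. On the circle, the sharp logarithmic loss in $L^6$ was obtained in \cite{DFGGL,LY}. The short-time estimate and its inverse were proved very recently by Xu--Yang--Zhang \cite{XYZ}.

\subsubsection{Domains}
The study of NLS in domains goes back to Brezis--Gallou\"et \cite{BG}, who solved the planar cubic equation. Outside obstacles, the energy-critical local theory was developed in \cite{IvP,BSS}, and Killip--Visan--Zhang \cite{KVZ} proved large-data scattering for a smooth strictly convex obstacle. Inside a smooth domain, the estimates of Anton \cite{An} and Blair--Smith--Sogge \cite{BSS} lose derivatives, and in three dimensions they reach only some subcritical powers. The cubic equation was studied by Planchon \cite{Pl} and Ivanovici \cite{Iv}. A rectangular box can be reflected to a torus, but this is impossible once the cross-section is curved. We know of no earlier well-posedness theorem for \eqref{NLS} in a bounded circular cylinder, even for small data.

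\subsection{Main results}
Solutions are understood in the sense of Definition \ref{defn:sol}. Let $\D$ be the domain of the Dirichlet Laplacian on $X$.

\begin{thm}[Large data]\label{thm:large}
Let $\Omega$ be bounded with $C^1$ boundary. For every $u_0\in H^1_0(X)$, problem \eqref{NLS} has a unique global solution. It conserves mass and energy, and $u_0\mapsto u$ is continuous from $H^1_0(X)$ to $C([-T,T];H^1_0(X))$ for every $T$. If $u_0\in\D$, then $u\in C(\R;\D)$ and
\[
\n{u(t)}_\D\le (C+\n{u_0}_\D)^{2e^{C|t|}},\qquad C=C(\E(u_0),\Omega).
\]
\end{thm}

\begin{thm}[Arbitrary cross-sections]\label{thm:small}
There is an absolute constant $\ee_0>0$ such that, for every open set $\Omega\subset\R^2$, the conclusions of Theorem \ref{thm:large} hold for all data with $\n{u_0}_{H^1}\le\ee_0$.
\end{thm}

On $(0,\pi)\times\Omega$ the last hypothesis is a smallness condition on the energy alone, by Poincar\'e's inequality. We do not prove a large-data result for arbitrary $\Omega$. Uniqueness is proved under the spacetime condition in Definition \ref{defn:sol}. The proofs use no information on the eigenvalues of $\Omega$. Their two deep inputs are \cite{CKSTT} and the preprint \cite{XYZ}, which are stated as Theorems \ref{thm:R3} and \ref{thm:XYZ}.

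\subsection{Outline of the proof}
Write $z=(x,y)$, with $x$ along the axis and $y\in\Omega$. As in Tzvetkov--Visciglia \cite{TV}, we regard $u$ as a one-dimensional wave with values in $L^2(\Omega)$.

\subsubsection*{\bf Step 1} A scale-invariant estimate in $L^6_{t,x}L^\infty_y$ on logarithmically short intervals.

The one-dimensional theory controls each dyadic frequency. Since $H^1_0(\Omega)\not\subset L^\infty$, it does not control their sum. We sum them using two facts.
\begin{itemize}
\item[$-$] The effect of $\partial\Omega$ on a wave at one scale is bounded by a capacity times a survival probability. These products are summable over all scales (Lemma \ref{lem:cap}).
\item[$-$] The remaining free waves cannot stay focused, so distant scales peak at different places (Lemma \ref{lem:b}).
\end{itemize}

\subsubsection*{\bf Step 2} Large data on logarithmically short intervals.

We use induction on energy \cite{B99,KM} and the comparison method of \cite{IP,IPS}, with a half-space limit as in \cite{KVZ}. The ingredients are as follows.
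\begin{itemize}
\item[$-$] A large spacetime norm forces the nonlinear solution to concentrate at a point (Proposition \ref{prop:conc}).
\item[$-$] The resulting bubble follows a Euclidean solution and then becomes extinct. It decouples from the rest of the solution by a local virial inequality, which needs only a $C^1$ boundary (Lemma \ref{lem:vanish}).
\end{itemize}

\subsubsection*{\bf Step 3} Globalization.

We iterate on logarithmic intervals as in \cite{HK1}. The loss in the resulting $L^2$ difference estimate is small enough for an argument of Yudovich type \cite{Yu}, which reaches the energy space.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the notation and the estimates on the circle. Section \ref{sec:str} carries out Step 1, and Section \ref{sec:lwp} gives the local theory. Euclidean profiles are studied in Section \ref{sec:prof}, and the theorems are proved in Section \ref{sec:main}. Lemma \ref{lem:cap} is proved in Appendix \ref{sec:app}.

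\section{Preliminaries}\label{sec:prelim}

Odd extension in $x$ reduces both theorems to $X=\T\times\Omega$, which we assume from now on. In Sections \ref{sec:prelim}--\ref{sec:lwp} the set $\Omega$ is arbitrary, and no constant depends on it.

\subsection{Notations}
Let $A\ge0$ be the Dirichlet Laplacian of $\Omega$, with form domain $H^1_0(\Omega)$. Put
\[
H=-\partial_x^2+A,\qquad \n f_\D=\n{(1+H)f}_2,\qquad F(u)=|u|^4u.
\]
Functions on $\Omega$ are extended by zero, and $e^{it\Delta}$ always denotes a free evolution without boundary.

Let $\Pi_M=\mathbf 1_{[0,M^2]}(H)$. Fix a smooth nonincreasing function $\vartheta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set $P_1=\vartheta(H)$, and $P_K=\vartheta(H/K^2)-\vartheta(4H/K^2)$ for dyadic $K\ge2$. The Dirichlet heat kernel is nonnegative and bounded by the free one. This gives, for $K\ge1$,
\begin{equation}\label{eq:bern}
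\n g_{L^\infty(\Omega)}\lesssim K\n{(1+A/K^2)g}_2,\qquad
\n{\Pi_Kf}_\infty\lesssim K^{3/2}\n f_2,\qquad
\n f_\infty^2\lesssim\n f_{H^1}\n f_\D .
\end{equation}
These bounds hold uniformly if $\T$ is replaced by a longer circle.

\subsection{Function spaces and definition of solutions}
On a time interval $I$, set
\begin{gather*}
\n u_Z=\n u_{L^6_{t,x}L^\infty_y},\qquad
\n u_Y=\n u_Z+\n{(u,\nabla u)}_{L^6_{t,x}L^2_y},\qquad
\n u_S=\n u_Y+\n u_{L^\infty_tH^1},\\
\n G_{\NN_0}=\n{(G,\nabla G)}_{L^{6/5}_{t,x}L^2_y},\qquad \NN=\NN_0+L^1_tH^1_0 .
\end{gather*}
Elements of $\NN_0$ take values in $H^1_0(\Omega)$ for almost every $(t,x)$. H\"older's inequality gives
\begin{equation}\label{eq:nl}
\n{F(u)}_{\NN_0}\lesssim\n u_Z^4\n u_Y,\qquad
\n{F(u)-F(v)}_{\NN_0}\lesssim(\n u_Z+\n v_Z)^3(\n u_Y+\n v_Y)\n{u-v}_Y .
\end{equation}
For $|I|\le1$, \eqref{eq:bern} and the embedding $H^{1/3}(\T)\subset L^6$ give
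\begin{equation}\label{eq:tail}
\n{(1-\Pi_M)u}_{L^\infty(I\times X)}+\n{(1-\Pi_M)u}_{S(I)}\lesssim M^{-1/2}\n u_{L^\infty_t\D}.
\end{equation}

\begin{defn}[Solutions]\label{defn:sol}
A \emph{solution} on $I$ is a function $u\in C(I;H^1_0)$ that satisfies $i\partial_tu=Hu+F(u)$ in $H^{-1}$ and has the following property. For each compact interval $I'\subset I$ there is $C$ such that
\begin{equation}\label{eq:class}
\n{\Pi_Mu}_{Z(J)}^6\le C(1+|J|\log M)\qquad\text{for all $M\ge3$ and all intervals $J\subset I'$.}
\end{equation}
A solution is \emph{regular} if $u\in C(I;\D)\cap C^1(I;L^2)$. In that case \eqref{eq:class} is automatic.
\end{defn}

\subsection{Waves on the circle}

\begin{thm}[{\cite[Theorem 1.2 and Remark 1.2]{XYZ}}]\label{thm:XYZ}
Let $h\in L^2(\T)$ have at most $m$ nonzero Fourier coefficients, and let $I$ be a compact interval.
\begin{enumerate}
\item $\n{e^{it\partial_x^2}h}_{L^6(I\times\T)}\lesssim(1+|I|\log(2+m))^{1/6}\n h_2$.
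\item For each $\beta>0$ there is $\gamma_0>0$ with the following property. Suppose that $\n h_2\le1$, $|I|\log(2+m)\le\gamma_0$ and $\n{e^{it\partial_x^2}h}_{L^6(I\times\T)}\ge\beta$. Then
\[
\Big|\sum_{k\in\mathcal J}\widehat h(k)e^{ikx_0-ik^2t_0}\Big|\ge\gamma_0(\#\mathcal J)^{1/2}
\]
for some nonempty interval of integers $\mathcal J$ and some $(t_0,x_0)\in I\times\T$.
\end{enumerate}
\end{thm}

By Minkowski's inequality, (1) also holds for $h$ with values in a Hilbert space $\hh$. In the rest of this section $h$ is $\hh$-valued, and $|\cdot|$ denotes the norm of $\hh$. The next lemma is a version of the extinction lemma of \cite{IP}.

\begin{lem}[Extinction]\label{lem:ext}
Let $h$ have frequencies in $[\xi-N,\xi+N]$, where $\xi$ and $N\ge2$ are integers. Suppose that $\n h_2+N^{1/2}\n h_1\le B$. Then, for $T\ge1$ and $\delta\le1$,
\[
\int_{TN^{-2}\le|t|\le\delta}\int_\T|e^{it\partial_x^2}h|^6\,dx\,dt\lesssim B^6(T^{-1}+\delta\log N).
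\]
\end{lem}

\begin{proof}
By Galilean invariance we may take $\xi=0$. Write $t/2\pi=a/q+\theta$ with $(a,q)=1$, $q\le N$ and $|\theta|\le1/(qN)$. By \cite[Lemma 3.18]{B93}, the evolution of the de la Vall\'ee Poussin kernel of order $N$ is $O(Nq^{-1/2}(1+N|\theta|^{1/2})^{-1})$. Estimating four factors in $L^\infty$ and two in $L^2$, we get
\[
\int_\T|e^{it\partial_x^2}h|^6\,dx\lesssim B^6N^2q^{-2}(1+N^2|\theta|)^{-2}.
\]
The fraction $0/1$ contributes $O(B^6/T)$ to the time integral. Any other fraction contributes $O(B^6q^{-2})$, and it occurs only if $0<|a|\le2\delta q$. Summing over $a$ and $q$ finishes the proof.
\end{proof}

Let $K$ and $\Lambda\ge2$ be dyadic, and suppose that
\begin{equation}\label{eq:grid}
|I|\le1,\qquad K^2|I|\ge\Lambda^4 .
\end{equation}
Divide $I$ into equal intervals of length $\tau\in[\Lambda/K^2,2\Lambda/K^2]$, and $\T$ into equal arcs of length $\ell\in[\Lambda/K,2\Lambda/K]$. Their products are called \emph{boxes}. A \emph{step function} is a nonnegative function that is constant on each box.

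\begin{lem}\label{lem:step}
Assume \eqref{eq:grid} and $|I|\log K\lesssim1$. Suppose that the frequencies of $h$ lie in a subinterval of $[-K,K]$ of length at most $2K/\Lambda$. Then $|e^{it\partial_x^2}h|\le D$ for a step function $D$ with $\n D_6\lesssim\n h_2$.
\end{lem}

\begin{proof}
Let $\xi$ be one of the frequencies, and put $\Gamma=e^{-i\xi x+i\xi^2t}e^{it\partial_x^2}h$. The operators $\ell\partial_x$ and $\tau\partial_t$ multiply the coefficients of $\Gamma$ by bounded numbers. Hence $\Gamma$, $\ell\partial_x\Gamma$ and $\tau\partial_t\Gamma$ are all $O(\n h_2)$ in $L^6$, by Theorem \ref{thm:XYZ}(1). Now apply the embedding $W^{1,6}\subset L^\infty$ on each box.
\end{proof}

\begin{lem}\label{lem:struct}
For each $\beta>0$ there are $\gamma,C_\beta>0$ with the following property. Assume \eqref{eq:grid} and $|I|\log K\le\gamma$. If $h$ has frequencies in $[-K,K]$ and $\n h_2\le1$, then on $I\times\T$
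\[
|e^{it\partial_x^2}h|\le r+D+s,\qquad \n r_6\le\beta,\quad \n D_6\le C_\beta,\quad K\n s_2\le C_\beta\Lambda,
\]
where $r,s\ge0$ and $D$ is a step function.
\end{lem}

\begin{proof}
First let $h$ be scalar. If its evolution has $L^6$ norm at least $\beta/2$, then by Theorem \ref{thm:XYZ}(2) it has inner product $\gtrsim\gamma_0$ with a unit vector
\[
(2\pi\#\mathcal J)^{-1/2}\sum_{k\in\mathcal J}e^{ik(x-x_0)+ik^2t_0},\qquad \mathcal J\subset[-K,K],\quad t_0\in I.
\]
Subtract the orthogonal projection onto this packet, and repeat. The process stops after $O(\gamma_0^{-2})$ steps, and the evolution of the remainder goes into $r$. It is therefore enough to treat one packet, with a smaller $\beta$.

Put $N=\#\mathcal J$. If $N\le K/\Lambda$, use Lemma \ref{lem:step}. Otherwise replace $\mathbf 1_{\mathcal J}$ by a trapezoidal cutoff. This makes an arbitrarily small $L^2$ error, whose evolution goes into $r$. The new packet has $L^1$ norm $O_\beta(N^{-1/2})$ at time $t_0$. By Lemma \ref{lem:ext}, its part on $|t-t_0|\ge TN^{-2}$ can be put into $r$, once $T=T(\beta)$ is large and $\gamma$ is small. The remaining part has $L^2_{t,x}$ norm $O(T^{1/2}/N)$ and goes into $s$.

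In general, $h$ takes values in a finite-dimensional subspace of $\hh$. Let $g$ be a standard complex Gaussian vector in that subspace, and put $h_g=\langle h,g\rangle$. Then
\[
|e^{it\partial_x^2}h|=\tfrac2{\sqrt\pi}\,\mathbb E|e^{it\partial_x^2}h_g|,\qquad \mathbb E\n{h_g}_2\le1 .
\]
The nonnegative functions with a majorant of the stated form make up a convex set containing $0$. By weak compactness, this set is closed in $L^6$. So the scalar case implies the general one, with the constants doubled.
\end{proof}

\section{Strichartz estimates on cylinders}\label{sec:str}

The first lemma compares the flow in $\Omega$ with the free flow in the plane.

\begin{lem}\label{lem:cap}
Let $\eta>0$, and let $\Lambda\ge2$ be dyadic. There are functions $\omega_K\ge0$ on $\Omega$, indexed by dyadic $K$, such that $\sup_y\sum_K\omega_K(y)\lesssim_\eta\Lambda^\eta$ and the following holds. If $g=\mathbf 1_{[0,K^2]}(A)g$, $\wt g=e^{A/K^2}g$ and $|t|\le2\Lambda/K^2$, then
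\begin{equation}\label{eq:cap}
|e^{-itA}g(y)|\lesssim_\eta K^{1/2}\n{e^{it\Delta}\wt g}_{L^4(\R^2)}+\big(\Lambda^{-1}+\omega_K(y)\big)K\n g_2 .
\end{equation}
\end{lem}

The proof is given in Appendix \ref{sec:app}. We fix $\eta=1/576$.

Throughout this section, $M\ge3$ and $|I|\log M\le1$. For $f=\Pi_Mf$, put
\[
u_K=e^{-itH}P_Kf,\qquad \ee_K=K\n{P_Kf}_2,\qquad d_K(t,x)=\n{(Ku_K,\partial_xu_K)}_{L^2_y}.
\]
Since $e^{-itA}$ is unitary, $d_K$ is the modulus of a Hilbert-valued free wave on $\T$ with frequencies in $[-K,K]$. By \eqref{eq:bern}, Theorem \ref{thm:XYZ}(1) and Bernstein's inequality,
\begin{equation}\label{eq:d}
\n{u_K}_{L^\infty_y}\lesssim d_K,\qquad \n{d_K}_6\lesssim\ee_K\min\{1,(K^2|I|)^{1/6}\}.
\end{equation}

Assume \eqref{eq:grid}. On each time interval $[t_j,t_j+\tau)$ of the grid, let $V$ be the free Schr\"odinger wave on $\T\times\R^2$ with $V(t_j)=e^{A/K^2}u_K(t_j)$. Define
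\[
b_K(t,x)=K^{1/2}\n{V(t,x,\cdot)}_{L^4(\R^2)}.
\]

\begin{lem}\label{lem:b}
We have $b_K\lesssim d_K$ and $|u_K|\lesssim b_K+(\Lambda^{-1}+\omega_K(y))d_K$. Moreover, for every step function $D$,
\begin{equation}\label{eq:min}
\n{\min(D,b_K)}_6\lesssim\Lambda^{-1/24}\n D_6^{2/3}\ee_K^{1/3}.
\end{equation}
\end{lem}

\begin{proof}
The evolutions in $y$ are unitary and commute with $e^{it\partial_x^2}$. Hence $\n{(KV,\nabla V)}_{L^2_y}\lesssim d_K$ pointwise, and Sobolev's inequality gives $b_K\lesssim d_K$. The second claim is \eqref{eq:cap}, applied for each $(t,x)$ to $g=[e^{i(t-t_j)\partial_x^2}u_K(t_j)](x)$.

Let $Q$ be a box, and let $Q^*$ be obtained by tripling its arc. Take a cutoff $\chi(x)$ equal to one on the arc of $Q$ and supported in the tripled arc. Then $\chi V$ solves a Schr\"odinger equation on $\R^3$ whose source has $L^2_y$ norm $O(d_K/\ell)$. Apply the Euclidean Strichartz estimate, and average over the choice of initial time. This gives
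\[
\n{\chi V}_{L^{8/3}_tL^4_{x,y}}\lesssim(K^{-1}\tau^{-1/2}+\tau^{1/2}\ell^{-1})\n{d_K}_{L^2(Q^*)}\lesssim\Lambda^{-1/2}\n{d_K}_{L^2(Q^*)}.
\]
Since $K^{1/2}\tau^{1/8}\ell^{1/4}\sim\Lambda^{3/8}$, H\"older's inequality yields $\n{b_K}_{L^2(Q)}\lesssim\Lambda^{-1/8}\n{d_K}_{L^2(Q^*)}$. Summing over the boxes,
\[
\iint\min(D,b_K)^6\le\iint D^4b_K^2\lesssim\Lambda^{-1/4}\n D_6^4\n{d_K}_6^2 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:str}
For every set $\mathcal S$ of dyadic numbers,
\[
\Big\|\sum_{K\in\mathcal S}u_K\Big\|_{Z(I)}\lesssim\Big(\sup_{K\in\mathcal S}\ee_K\Big)^{1/2}\n f_{H^1}^{1/2}.
\]
\end{prop}

\begin{proof}
We first show that any $n$ frequencies with $\ee_K\le\ee$ contribute $O(n^{1/4}\ee)$. Choose $\Lambda\sim(2n)^{48}$. By \eqref{eq:d}, the frequencies with $K^2|I|<\Lambda^4$ contribute $O(\ee\log\Lambda)$. For the others, Lemmas \ref{lem:b} and \ref{lem:cap} give
\[
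\sup_y\sum_K|u_K|\lesssim\sum_Kb_K+(n\Lambda^{-1}+\Lambda^\eta)\max_Kd_K .
\]
Here $\n{\max_Kd_K}_6\lesssim n^{1/6}\ee$ and $\Lambda^\eta\sim n^{1/12}$. Comparing each $b_K$ with the largest one, we also have
\[
\sum_Kb_K\lesssim\log\Lambda\cdot\max_Kb_K+\sum_{K'\le K/\Lambda}\min(b_{K'},b_K).
\]
If $K'\le K/\Lambda$, Lemma \ref{lem:step} bounds $b_{K'}\lesssim d_{K'}$ by a step function for the grid of $K$, with $L^6$ norm $O(\ee)$. By \eqref{eq:min}, the last sum therefore has $L^6$ norm $O(n^2\Lambda^{-1/24}\ee)=O(\ee)$. This proves the claim.

Now normalize $\n f_{H^1}=1$. There are $O(4^m)$ frequencies with $\ee_K\sim2^{-m}$, and together they contribute $O(2^{-m/2})$. It remains to sum over $m$.
\end{proof}

\begin{cor}\label{cor:str}
Let $(i\partial_t-H)w=G$ on $I$, and let $t_0\in I$. Let $\Pi=m(H)$, where $|m|\le1$ and $m=0$ on $(M^2,\infty)$. Then
\begin{align}
\n{\Pi w}_{S}&\lesssim\n{w(t_0)}_{H^1}+\n G_{\NN},\label{eq:S1}\\
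\n{\Pi w}_{L^\infty_tL^2\cap L^6_{t,x}L^2_y}&\lesssim\n{\Pi w(t_0)}_2+\n G_{L^{6/5}_{t,x}L^2_y+L^1_tL^2}.\label{eq:S0}
\end{align}
Estimate \eqref{eq:S0} also holds when $\Pi$ is the projection onto an interval of $x$-frequencies of length $M$.
\end{cor}

\begin{proof}
For $G=0$, use Theorem \ref{thm:XYZ}(1) and Proposition \ref{prop:str}. By duality, $G\mapsto\int_Ie^{isH}\Pi G\,ds$ maps $L^{6/5}_{t,x}L^2_y$ to $L^2$. Applying this to $G$, $\partial_xG$ and $A^{1/2}G$ shows that it also maps $\NN_0$ to $H^1_0$. The Christ--Kiselev lemma \cite{CK} and Minkowski's inequality give the retarded estimates.
\end{proof}

\section{Local well-posedness and stability}\label{sec:lwp}

\subsection{Regular solutions}
If $F$ is truncated outside a disc, it becomes globally Lipschitz on $L^2$. The truncated equation has global solutions in $C(\R;\D)\cap C^1(\R;L^2)$ for data in $\D$ \cite[Section 4.3]{CH}. Since $\D\subset L^\infty$, each $u_0\in\D$ generates a unique maximal regular solution of \eqref{NLS}. This solution conserves mass and energy, and it continues as long as $\n u_\D$ stays bounded.

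We have $\re\langle Hu,F(u)\rangle\ge0$ and $\n{F(u)}_2\le\n u_\infty^2\n u_6^3$. With \eqref{eq:bern}, these give
\begin{equation}\label{eq:ut}
\n{Hu}_2\le\n{\partial_tu}_2\lesssim_{\E(u)}\n u_\D .
\end{equation}

\begin{defn}
A compact interval $I$ and a number $M\ge3$ are \emph{admissible} for $u$ if
\[
|I|\log M\le1,\qquad \sup_{t\in I}\n{u(t)}_\D\le M^{1/8}.
\]
We say that $\mathbf P(L)$ holds if there are $\delta,B>0$ with the following property. Every regular solution with $\E(u)\le L$ satisfies $\n u_{Z(I)}\le B$ whenever $(I,M)$ is admissible for $u$, $M\ge1/\delta$ and $|I|\log M\le\delta$.
\end{defn}

For a regular solution and an admissible pair, \eqref{eq:S1}, \eqref{eq:tail} and \eqref{eq:nl} give
\begin{equation}\label{eq:apriori}
\n u_{S(I)}\lesssim\E(u)^{1/2}+\n u_{Z(I)}^4\n u_{S(I)}+M^{-3/8}.
\end{equation}
A continuity argument yields the small-energy case.

\begin{prop}\label{prop:small}
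There is an absolute constant $L_0>0$ such that $\mathbf P(L_0)$ holds for every $\Omega$.
\end{prop}

\begin{lem}\label{lem:diff}
Let $u,v$ be regular solutions with $\E\le L$ and with $Z(I)$ norms at most $B$. Let $(I,M)$ be admissible for both, and let $t_0\in I$. Then, with $C=C(B,L)$,
\[
\n u_{S}+\n{F(u)}_{\NN_0}\le C,\qquad
\n{u-v}_{L^\infty_tL^2}\le C\n{u(t_0)-v(t_0)}_2,\qquad
\n u_{L^\infty_t\D}\le C\n{u(t_0)}_\D .
\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:apriori} by subdividing $I$.

For the second, put $w=u-v$ and write $F(u)-F(v)=V_1w+V_2\bar w$, where the $V_i$ are quartic in $u,v,\bar u,\bar v$. By \eqref{eq:tail}, replacing $u,v$ by $\Pi_Mu,\Pi_Mv$ changes each $V_i$ by $O(1)$ in $L^\infty$. The new potentials have $x$-frequencies at most $4M$ and are bounded in $L^{3/2}_{t,x}L^\infty_y$. Split $I$ into $O_B(1)$ intervals on which this norm and the length are both at most a small number $\rho$.

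Let $w_k$ be the part of $w$ with $x$-frequencies in $[kM,(k+1)M)$. Let $a_k$ be its norm in $L^\infty_tL^2\cap L^6_{t,x}L^2_y$ on one of these intervals, and let $t_1$ be a point of that interval. The new potentials couple $w_k$ only to those $w_j$ with $|j-k|\le6$ or $|j+k|\le6$. Apply \eqref{eq:S0} to each $w_k$, and put the contribution of the bounded remainders in $L^1_tL^2$. Square-summing gives
\[
\sum_ka_k^2\lesssim\n{w(t_1)}_2^2+\rho^2\sum_ka_k^2 .
\]
The sum is finite because $w\in L^\infty_t\D$, so the second bound follows.

Finally, take $v=u(\cdot+h)$, divide by $h$ and let $h\to0$. This bounds $\n{\partial_tu}_2$, and \eqref{eq:ut} gives the third bound.
\end{proof}

\subsection{Stability}

\begin{prop}\label{prop:stab}
For each $B$ there is $\ee_1>0$ with the following property. Let $u$ be a regular solution, let $\wt u\in C(I;\D)$, and let $(I,M)$ be admissible for both. Suppose that $\n{\wt u}_{S(I)}\le B$ and that, for some $t_0\in I$,
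\[
\n{u(t_0)-\wt u(t_0)}_{H^1}+\n{(i\partial_t-H)\wt u-F(\wt u)}_{\NN(I)}+M^{-3/8}\le\ee_1 .
\]
Then $\n{u-\wt u}_{S(I)}\le1$.
\end{prop}

\begin{proof}
Put $w=u-\wt u$, and split $I$ into $O_{B,\rho}(1)$ intervals on which $\n{\wt u}_Z\le\rho$. On such an interval, with a point $t_1$ in it, \eqref{eq:S1}, \eqref{eq:tail} and \eqref{eq:nl} give
\[
\n w_S\lesssim\n{w(t_1)}_{H^1}+\ee_1+(\rho+\n w_S)^3(B+\n w_S)\n w_S .
\]
Choose $\rho=\rho(B)$ small, and then $\ee_1$ small. A continuity argument on successive intervals proves the claim.
\end{proof}

\section{Euclidean profiles}\label{sec:prof}

In this section $\Omega$ is bounded with $C^1$ boundary. We pass to subsequences without comment.

\subsection{Frames}
A \emph{frame} is a sequence $(K_n,z_n)$ with $K_n\to\infty$ and $z_n=(x_n,y_n)\in X$. Put
\[
\Omega_n=K_n(\Omega-y_n),\qquad X_n=(\R/2\pi K_n\mathbb Z)\times\Omega_n,\qquad (\G_n\psi)(z)=K_n^{1/2}\psi(K_n(z-z_n)).
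\]
The sets $\Omega_n$ converge to a set $\Omega_\infty$, which is either the plane or a half-plane. In the second case $\partial\Omega_n\to\partial\Omega_\infty$ locally in $C^1$. Let $X_\infty=\R\times\Omega_\infty$, and denote the corresponding Dirichlet operators by $A_n,H_n,A_\infty,H_\infty$. We view functions on $X_n$, and also their gradients, as functions on $\{|x|<\pi K_n\}$ extended by zero. The next lemma is an instance of Mosco convergence \cite{Mo}.

\begin{lem}\label{lem:conv}
Let $h_n\in L^2(X_n)$ converge to $h$ in $L^2(\R^3)$, and let $m$ be bounded and continuous. Then $m(H_n)h_n\to m(H_\infty)h$ in $L^2$. If $(1+\lambda)m(\lambda)$ is bounded, then the gradients converge as well. The convergence is locally uniform in $t$ for $m(\lambda)=e^{-it\lambda}$. The same statements hold for $A_n$.
\end{lem}

\begin{proof}
Let $w_n=(1+H_n)^{-1}h_n$. Any weak limit $w$ lies in $H^1(\R^3)$ and vanishes outside $X_\infty$, so $w\in H^1_0(X_\infty)$. Testing against $C_c^\infty(X_\infty)$ gives $w=(1+H_\infty)^{-1}h$. Since
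\[
\n{w_n}_{H^1}^2=\langle h_n,w_n\rangle\to\langle h,w\rangle=\n w_{H^1}^2,
\]
the convergence is strong in $H^1$. The Stone--Weierstrass theorem extends the $L^2$ convergence to every $m\in C_0([0,\infty))$. Approximating $h$ by functions of bounded spectrum gives the statements for bounded $m$ and for $e^{-it\lambda}$. For the gradients, factor out one resolvent.
\end{proof}

Let $p_n$ be the kernel of $e^{-H_n}$, or of $e^{-A_n}$, with one variable at the origin. These functions are bounded in $H^1$ and have Gaussian tails. We may therefore assume that $p_n\to p$ in $L^2$, where $p$ is bounded by a Gaussian.

\begin{lem}\label{lem:C1}
Fix $\Lambda$. In \eqref{eq:cap}, the factor $\Lambda^{-1}+\omega_K(y)$ may be replaced by a number that tends to $0$ as $K\to\infty$, uniformly in $g,t,y$. The implicit constant is absolute. In particular, $\n{u_K}_{L^\infty_y}\lesssim b_K+o(1)d_K$.
\end{lem}

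\begin{proof}
Take any sequence $K_n\to\infty$, $y_n$, $t_n$, $g_n$, and rescale so that $\n{g_n}_2=1$ and $t_n\to t$. By Lemma \ref{lem:conv},
\[
e^{-it_nA_n}g_n(0)=\int\wt g_n\,e^{-it_nA_n}p_n=\int\wt g_n\,e^{-itA_\infty}p+o(1).
\]
We have $e^{-itA_\infty}p=\mathbf 1_{\Omega_\infty}e^{it\Delta}p^\sharp$, where $p^\sharp$ is the odd extension of $p$, or $p$ itself if $\Omega_\infty=\R^2$. Since $\wt g_n$ vanishes outside $\Omega_n$, the indicator can be dropped at a cost $o(1)$. Thus the expression equals $\int p^\sharp e^{it_n\Delta}\wt g_n+o(1)$. Finally, $\n{p^\sharp}_{4/3}\lesssim1$.
\end{proof}

\subsection{Concentration}
A \emph{short sequence} consists of regular solutions $u_n$ with $\E(u_n)$ bounded, together with admissible pairs $(I_n,M_n)$ such that $M_n\to\infty$ and $|I_n|\log M_n\to0$.

\begin{prop}\label{prop:conc}
Let $u_n$ be a short sequence with $\n{u_n}_{Z(I_n)}=1$. Then there are times $t_n\in I_n$ and a frame with $K_n\le3M_n$ such that $|P_{K_n}u_n(t_n,z_n)|\ge cK_n^{1/2}$ for some $c>0$.
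\end{prop}

\begin{proof}
Put $w_n=\Pi_{M_n}u_n$. By \eqref{eq:tail} and \eqref{eq:bern}, it is enough to prove the conclusion for $w_n$. By Lemma \ref{lem:diff}, $F(u_n)$ is bounded in $\NN_0(I_n)$. Given an integer $J$, split $I_n$ into $J$ intervals on which this norm is $O(J^{-5/6})$. By \eqref{eq:S1}, $w_n$ then differs from a piecewise linear solution by $O(J^{-2/3})$ in $Z(I_n)$. The same is true after applying any multiplier $m(H)$ with $|m|\le1$.

Fix a large $J$, and apply Proposition \ref{prop:str} to each of the $J$ linear solutions. We obtain sets $\mathcal K_n$ of bounded cardinality such that $\n{\sum_{K\notin\mathcal K_n}P_Kw_n}_Z\le\frac12$. Hence $\n{P_{K_n}w_n}_Z\ge c_0>0$ for some $K_n\le3M_n$. Bernstein's inequality gives $K_n^2|I_n|\gtrsim1$, so $K_n\to\infty$.

Put $a_n(t,x)=\n{P_{K_n}w_n}_{L^\infty_y}$. We claim that for each $\beta>0$ there are nonnegative functions $r_n,s_n$ with
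\begin{equation}\label{eq:rs}
a_n\le r_n+s_n,\qquad \limsup_n\n{r_n}_6\le\beta,\qquad \limsup_nK_n\n{s_n}_2<\infty .
\end{equation}
Using the piecewise linear approximation with a new $J=J(\beta)$, it is enough to prove this for a linear wave $u_{K_n}$ of bounded $H^1$ norm on a subinterval $I$, with a smaller $\beta$. Let $\Lambda$ be large. If $K_n^2|I|<\Lambda^4$, take $s_n=Cd_{K_n}$. Otherwise, apply Lemma \ref{lem:struct} to $d_{K_n}$. By \eqref{eq:d} and Lemma \ref{lem:C1},
\[
\n{u_{K_n}}_{L^\infty_y}\lesssim\min(d_{K_n},b_{K_n})+o(1)d_{K_n}\le r+s+\min(D,b_{K_n})+o(1)d_{K_n}.
\]
The bound for $\n D_6$ does not depend on $\Lambda$. So by \eqref{eq:min} the third term is as small in $L^6$ as we wish, once $\Lambda$ is large. This proves \eqref{eq:rs}.

Let $\mu_n=K_n^{-1/2}\n{a_n}_\infty$. Then $a_n\le r_n+\min(s_n,\mu_nK_n^{1/2})$, and therefore
\[
c_0\le\n{r_n}_6+\mu_n^{2/3}(K_n\n{s_n}_2)^{1/3}.
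\]
Taking $\beta=c_0/2$ shows that $\mu_n$ is bounded below.
\end{proof}

\subsection{Decoupling from the remainder}
In this subsection $v_n$ is a short sequence on intervals $I_n\ni0$, and $(K_n,z_n)$ is a frame with $K_n\le M_n^{1/10}$. We assume that
\begin{equation}\label{eq:v}
\n{v_n}_{S(I_n)}\le B,\qquad \G_n^{-1}v_n(0)\to0\quad\text{in }L^2_{\rm loc}(\R^3).
\end{equation}
\emph{Rescaled variables} means that we apply $\G_n^{-1}$ and multiply time by $K_n^2$. In these variables, the \emph{window} is $K_n^2I_n\cap[-T,T]$.

\begin{lem}\label{lem:vanish}
For fixed $T$, the rescaled functions $v_n$ and $\nabla v_n$ tend to $0$ in $L^2_tL^2_{\rm loc}$ on the window.
\end{lem}

\begin{proof}
Let $\chi_R$ be a standard cutoff equal to one on $B_R$ and supported in $B_{2R}$. Local conservation of mass gives $|\partial_t\n{\chi_Rv_n}_2|\lesssim_B1/R$. By \eqref{eq:v},
\[
\limsup_n\sup_t\n{v_n(t)}_{L^2(B_{R_0})}\lesssim_B T/R\qquad\text{for all }R\ge R_0 .
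\]
Letting $R\to\infty$ shows that $v_n\to0$ in $L^\infty_tL^2_{\rm loc}$.

Let $e$ be the inner unit normal of $X_\infty$, or any unit vector if $X_\infty=\R^3$. Put
\[
W=\chi_R\,\big(z/\langle z\rangle+2e\big),\qquad \mathcal B=2W\cdot\nabla+\dv W .
\]
For large $n$, the field $z/\langle z\rangle+2e$ points strictly inward on $\partial X_n\cap B_{2R}$. Hence the flow $\Phi_s$ of $W$ maps $X_n$ into itself for $s\ge0$. For $v$ in the domain of $H_n$, it follows that $v_s=v\circ\Phi_{-s}\in H^1_0(X_n)$. Consequently
\[
\n{\nabla v_s}_2^2-\n{\nabla v}_2^2\ge2\re\langle H_nv,v_s-v\rangle .
\]
Divide by $s$ and let $s\downarrow0$, changing variables on the left. We get
\[
\int\dv W\,|\nabla v|^2-2\re\int(DW\,\nabla v)\cdot\nabla\bar v\ge-2\re\langle H_nv,W\cdot\nabla v\rangle .
\]
The operator $\mathcal B$ is antisymmetric. Using the equation for $v=v_n$, we obtain
\begin{align*}
\frac12\frac d{dt}\re\langle iv,\mathcal Bv\rangle&=\re\langle H_nv+F(v),\mathcal Bv\rangle\\
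&\ge2\re\int(DW\,\nabla v)\cdot\nabla\bar v+\re\int\bar v\,\nabla v\cdot\nabla\dv W+\frac23\int\dv W\,|v|^6 .
\end{align*}
The symmetric part of $DW$ is at least $\chi_R\langle z\rangle^{-3}-C/R$. Integration in time therefore gives
\[
\iint\chi_R\langle z\rangle^{-3}|\nabla v_n|^2\lesssim_B T/R+C_{R,T}\sup_t\n{v_n(t)}_{L^2(B_{2R})}.
\]
Let $n\to\infty$, and then $R\to\infty$.
\end{proof}

We use the Euclidean theory in the following form.

\begin{thm}[{\cite[Theorem 1.1 and Section 3]{CKSTT}}]\label{thm:R3}
For every $\phi\in\dot H^1(\R^3)$, the defocusing quintic NLS on $\R^3$ has a unique global strong solution $U$ with $U(0)=\phi$, and
\[
\n U_{L^4_tL^\infty}+\n{\nabla U}_{L^\infty_tL^2}\le C(\n{\nabla\phi}_2).
\]
Moreover, every function $w$ on $\R\times\R^3$ satisfies the linear estimate
\[
\n w_{L^4_tL^\infty}\lesssim\n{\nabla w(0)}_2+\n{\nabla(i\partial_t+\Delta)w}_{L^1_tL^2}
\]
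whenever $w(0)\in\dot H^1$ and $(i\partial_t+\Delta)w\in L^1_t\dot H^1$.
\end{thm}

By odd reflection, the same holds for the Dirichlet problem in a half-space.

\begin{prop}[Euclidean profiles]\label{prop:prof}
Assume \eqref{eq:v}, and let $\phi\in\dot H^1_0(X_\infty)$. There is $B'=B'(B,\phi)$ with the following property. For every $0<\ee<1$ there are $\psi\in C_c^\infty(X_\infty)$ and, for large $n$, functions $U_n\in C(I_n;\D)$ such that
\[
U_n(0)=\G_n\psi,\qquad \n{\nabla(\psi-\phi)}_2\le\ee,\qquad \n{U_n}_{L^\infty_t\D}\lesssim_\ee K_n,\qquad \n{U_n}_{S(I_n)}\le B',
\]
and
\[
\limsup_n\n{(i\partial_t-H)(v_n+U_n)-F(v_n+U_n)}_{\NN(I_n)}\le B'\ee .
\]
\end{prop}

\begin{proof}
Let $U$ be the solution on $X_\infty$ with data $\phi$. Then $F(U)\in L^1_t\dot H^1_0(X_\infty)$. Choose $\psi\in C_c^\infty(X_\infty)$ and $G\in C_c^\infty(\R\times X_\infty)$ within $\ee$ of $\phi$ and $F(U)$, in $\dot H^1$ and $L^1_t\dot H^1$ respectively. Let $\wt U$ solve $(i\partial_t-H_\infty)\wt U=G$ with $\wt U(0)=\psi$. By Theorem \ref{thm:R3},
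\begin{equation}\label{eq:FG}
\n{\nabla(F(\wt U)-G)}_{L^1_tL^2}\lesssim_\phi\ee .
\end{equation}
Define $U_n$ in rescaled variables by $(i\partial_t-H_n)U_n=G$ and $U_n(0)=\psi$. Then $\n{(1+H_n)U_n}_2\lesssim_\ee1$, which gives the bound in $\D$. The bound in $S$ follows from \eqref{eq:S1} and \eqref{eq:tail}. It remains to estimate the error, which is
\[
F(v_n)+G-F(v_n+U_n).
\]
In the original variables, \eqref{eq:S0} and \eqref{eq:tail} show that the $L^6_{t,x}L^2_y$ norm of $U_n$ tends to zero. The $L^1_tL^2$ norm of $G$ is $O_\ee(K_n^{-1})$, as is that of $F(U_n)$ on the window. So only the gradient parts of the norms matter below, and these are scale invariant.

\smallskip\noindent\emph{Outside the window.}
Let $I_n^T=\{t\in I_n:|t|>TK_n^{-2}\}$. We claim that
\begin{equation}\label{eq:extU}
\lim_{T\to\infty}\limsup_n\n{U_n}_{Y(I_n^T)}=0 .
\end{equation}
By Duhamel's formula, it is enough to consider $e^{-itH}\G_n\psi'$, with $\psi'$ in a bounded subset of $C_c^\infty(X_\infty)$ and with time shifted by $O(K_n^{-2})$. Cut the $x$-frequencies smoothly at $RK_n$. The high part has $H^1$ norm $O(1/R)$, so its evolution has $Y$ norm $O(1/R)+o(1)$.

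For the low part, equip the domain of $A$ with the norm $K_n\n{(1+A/K_n^2)g}_2$. This norm is preserved by $e^{-itA}$, and it controls $\n g_\infty$, $\n{\nabla_yg}_2$ and $K_n\n g_2$. In this norm, $\G_n\psi'$ and $K_n^{-1}\partial_x\G_n\psi'$ are $O(1)$ in $L^2_x$ and $O(K_n^{-1/2})$ in $L^1_x$. Apply Lemma \ref{lem:ext} with $N\sim RK_n$, and use $|I_n|\log K_n\to0$. Letting $n$, $T$ and $R$ tend to infinity in that order proves \eqref{eq:extU}.

For large $T$ we have $G=0$ on $I_n^T$. By \eqref{eq:nl} and \eqref{eq:extU}, we may fix $T$ so that the error on $I_n^T$ is at most $\ee$ for large $n$.

\smallskip\noindent\emph{Inside the window.}
We work in rescaled variables. By Lemma \ref{lem:conv}, $U_n(t)\to\wt U(t)$ in $L^2$ for every $t$, together with the gradients. By \eqref{eq:bern}, the $U_n$ are uniformly bounded. Hence $\nabla F(U_n)\to\nabla F(\wt U)$ in $L^1_tL^2$, and \eqref{eq:FG} controls $G-F(U_n)$. The remaining part of the error satisfies
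\[
|\nabla(F(v_n+U_n)-F(v_n)-F(U_n))|\lesssim(|v_n|+|U_n|)^3\big(|v_n||\nabla U_n|+|U_n||\nabla v_n|\big).
\]
It is therefore enough to show that $v_n\nabla U_n$ and $U_n\nabla v_n$ tend to zero in $L^3_{t,x}L^2_y$. Interpolating Lemma \ref{lem:vanish} with the bound for $\n{v_n}_S$, we see that $v_n$ and $\nabla v_n$ tend to zero in $L^3_{t,x}L^2_y$ on compact sets.

The functions $\nabla U_n$ are bounded in $L^\infty_tH^1_xL^2_y$, so they converge to $\nabla\wt U$ in $L^6_{t,x}L^2_y$. Approximate $\nabla\wt U$ in this norm by a bounded function of compact support, and use the bound for $\n{v_n}_Z$. This handles $v_n\nabla U_n$.

Next, $\chi_RU_n\nabla v_n\to0$ for each $R$. The functions $(1-\chi_R)U_n(t)$ are bounded in the domain of $H_n$, and hence in $L^2_xL^\infty_y$. Their $H^1$ norms converge to that of $(1-\chi_R)\wt U(t)$, which tends to zero as $R\to\infty$. The last inequality in \eqref{eq:bern} and dominated convergence now give
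\[
\lim_{R\to\infty}\limsup_n\n{(1-\chi_R)U_n}_Z=0
\]
on the window. Since $\nabla v_n$ is bounded in $L^6_{t,x}L^2_y$, this handles $U_n\nabla v_n$.
\end{proof}

\section{Proof of Theorems \ref{thm:large} and \ref{thm:small}}\label{sec:main}

\subsection{Induction on energy}

\begin{thm}\label{thm:P}
If $\Omega$ is bounded with $C^1$ boundary, then $\mathbf P(L)$ holds for every $L$.
\end{thm}

\begin{proof}
Let $L_c=\sup\{L:\mathbf P(L)\text{ holds}\}$, which is positive by Proposition \ref{prop:small}. Suppose that $L_c<\infty$. Then there is a short sequence with
\[
\limsup_n\E(u_n)\le L_c,\qquad \n{u_n}_{Z(I_n)}\to\infty .
\]
Apply Proposition \ref{prop:conc} on a subinterval where the $Z$ norm equals $1$, and translate time so that $t_n=0$.

\smallskip\noindent\emph{Removing a bubble.}
The functions $f_n=\G_n^{-1}u_n(0)$ converge to some $\phi\in\dot H^1_0(X_\infty)$, almost everywhere and in $L^2_{\rm loc}$, with weak convergence of the gradients. Put $m(\lambda)=\lambda^{-1}e^\lambda(\vartheta(\lambda)-\vartheta(4\lambda))$. Then
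\[
K_n^{-1/2}P_{K_n}u_n(0,z_n)=\int\nabla f_n\cdot\nabla\big(m(H_n)p_n\big).
\]
The second gradient converges strongly by Lemma \ref{lem:conv}, so $\phi\ne0$.

Choose $\phi_n\in C_c^\infty(X_\infty)$ tending to $\phi$ in $\dot H^1$, slowly enough that $\phi_n$ is supported in $X_n$ and $\n{\phi_n}_{H^2}=o(K_n)$. Put $r_n=u_n(0)-\G_n\phi_n$. By weak convergence and the Brezis--Lieb lemma,
\[
\limsup_n\E(r_n)\le L_c-\n{\nabla\phi}_2^2<L_c .
\]
Moreover, $\n{r_n}_\D\lesssim M_n^2$ and $\G_n^{-1}r_n\to0$ in $L^2_{\rm loc}$.

\smallskip\noindent\emph{The remainder.}
Let $v_n$ be the regular solution with data $r_n$. Let $I_n'$ be the largest subinterval of $I_n$ containing $0$ on which $\n{v_n}_\D\le M_n^3$. With $M_n$ replaced by $M_n^{40}$, the $v_n$ form a short sequence on $I_n'$. By the definition of $L_c$, their $Z$ norms are bounded. Lemma \ref{lem:diff} then gives $\n{v_n}_\D\lesssim M_n^2$ on $I_n'$. Hence $I_n'=I_n$ for large $n$, and \eqref{eq:v} holds.

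\smallskip\noindent\emph{Conclusion.}
Take $U_n$ from Proposition \ref{prop:prof}, and put $\wt u_n=v_n+U_n$. For large $n$, the pair $(I_n,M_n^{40})$ is admissible for both $u_n$ and $\wt u_n$. The bound $\n{\wt u_n}_S\le B+B'$ does not depend on $\ee$. Also
\[
\limsup_n\n{u_n(0)-\wt u_n(0)}_{H^1}=\limsup_n\n{\G_n(\phi_n-\psi)}_{H^1}\le\ee .
\]
For small $\ee$, Proposition \ref{prop:stab} shows that $\n{u_n}_{Z(I_n)}$ is bounded. This is a contradiction.
\end{proof}

\subsection{Global well-posedness}
Let $\n{u_0}_{H^1}\le b$. Since $\E(f)\lesssim\n f_{H^1}^2+\n f_{H^1}^6$, all the solutions used below have $\E\le L$ for some $L=L(b)$, and $L(b)\to0$ as $b\to0$. Property $\mathbf P(L)$ holds by Theorem \ref{thm:P} in the setting of Theorem \ref{thm:large}. In the setting of Theorem \ref{thm:small} it holds by Proposition \ref{prop:small}, if $\ee_0$ is small. The rest of the proof is the same in both cases.

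\subsubsection*{Regular data}
Let $\delta$ be given by $\mathbf P(L)$, let $R$ be large, and suppose that $\n{u(0)}_\D\le R$. Take $M=R^{16}$. As long as $\n u_\D\le R^2$, property $\mathbf P(L)$ and Lemma \ref{lem:diff} apply on every interval of length $\delta/\log M$. The interval $[0,T_0]$ is covered by $1+16T_0\delta^{-1}\log R$ of these, and the constants in Lemma \ref{lem:diff} multiply. Choose $T_0=T_0(L)$ so small that their product is at most $CR^{1/2}$.

By continuity, $u$ exists on $[-T_0,T_0]$. Any two such solutions satisfy
\begin{equation}\label{eq:final}
\sup_{|t|\le T_0}\n{u(t)}_\D\le R^2,\qquad
\sup_{|t|\le T_0}\n{u(t)-v(t)}_2\le CR^{1/2}\n{u(0)-v(0)}_2 .
\end{equation}
Iterating the first inequality gives global existence in $\D$, with the bound stated in Theorem \ref{thm:large}.

\subsubsection*{Existence in the energy space}
For dyadic $N$, let $u^N$ be the regular solution with data $\Pi_Nu_0$. We have $\n{\Pi_Nu_0}_\D\lesssim N$ and $\n{(1-\Pi_N)u_0}_2\lesssim N^{-1}$. By \eqref{eq:final}, the $u^N$ converge on $[-T_0,T_0]$ to a limit $u(t)=\Psi_tu_0$, and
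\[
\n{u-u^N}_{L^\infty_tL^2}\lesssim N^{-1/2}.
\]
The limit solves the equation and conserves mass. It agrees with the regular solution when $u_0\in\D$. On an $H^1$ ball,
\[
\n{\Psi_tf-\Psi_tg}_2\lesssim\inf_N\big(N^{-1/2}+N^{1/2}\n{f-g}_2\big)\lesssim\n{f-g}_2^{1/2}.
\]
By weak lower semicontinuity, $\E(\Psi_tu_0)\le\E(u_0)$. The H\"older estimate lets us pass to the limit in $\Psi_{-t}u^N(t)=\Pi_Nu_0$, which gives $\Psi_{-t}\Psi_tu_0=u_0$. So $\E$ is conserved, and the construction can be repeated for all time.

If $(t_n,f_n)\to(t,f)$ in $\R\times H^1_0$, then $\Psi_{t_n}f_n\to\Psi_tf$ in $L^2$, and the values of $\E$ converge. Each term of $\E$ is weakly lower semicontinuous, so the convergence holds in $H^1$. This proves continuity in time and continuous dependence on the data.

To verify \eqref{eq:class}, take $N\sim M^3$. By \eqref{eq:bern}, $\Pi_M(u-u^N)$ is bounded in $L^\infty$. An interval $J\subset[-T_0,T_0]$ splits into $O(1+|J|\log M)$ intervals of length at most $1/\log M$ on which $F(u^N)$ is bounded in $\NN_0$. On each of them, \eqref{eq:S1} bounds $\n{\Pi_Mu^N}_Z$. Summing sixth powers gives \eqref{eq:class}.

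\subsubsection*{Uniqueness}
Let $u,v$ be solutions with the same data. By Bernstein's inequality in $x$,
\[
\n{(\Pi_{2M}-\Pi_M)u}_{L^6_{t,x}L^2_y}\lesssim M^{-2/3}.
\]
Together with \eqref{eq:class}, this gives
\[
\n{F(u)-F(\Pi_Mu)}_{L^{6/5}_{t,x}L^2_y}\lesssim\sum_{j\ge0}(\log2^jM)^{2/3}(2^jM)^{-2/3}\lesssim M^{-1/2},
\]
and the same holds for $v$. Split $[0,T]$ into $O(1+T\log M)$ intervals of length at most $1/\log M$ on which $\Pi_Mu$ and $\Pi_Mv$ are small in $Z$. Applying \eqref{eq:S0} on each of them, we obtain
\[
\sup_{0\le t\le T}\n{\Pi_M(u-v)(t)}_2\le C^{1+T\log M}M^{-1/2}.
\]
For small $T$, the right side tends to zero as $M\to\infty$. Hence $u=v$ on $[0,T]$, and then everywhere by iteration and time reversal. This completes the proofs of Theorems \ref{thm:large} and \ref{thm:small}. \qed

\appendix
\section{Proof of Lemma \ref{lem:cap}}\label{sec:app}

For $y\in\Omega$ and $R>0$, define the capacity
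\[
\kappa(y,R)=\inf\Big\{\int|\nabla\varphi|^2:\ \varphi\in C_c^\infty(B(y,2R)),\ \varphi\ge1\text{ near }\overline{B(y,R)}\setminus\Omega\Big\}\le\frac{2\pi}{\log2}<10 .
\]
Let $w(y,s)=e^{-sA}1(y)$. This is the probability that Brownian motion with generator $\Delta$, started at $y$, stays in $\Omega$ up to time $s$. We prove the lemma with
\[
\omega_K(y)=\Lambda^{\eta/2}\,w(y,K^{-2})\,\kappa(y,\Lambda^3/K).
\]

\subsection{Summability}
The argument is a form of Maz'ya's quantitative Wiener estimate \cite{Ma}. Put $\kappa_i=\kappa(y,2^i)$ and $\Sigma_j=\sum_{i<j}\kappa_i$. The sum is finite because $\kappa_i=0$ for very negative $i$.

Start the motion on $\partial B(y,2^i)$. The probability that it hits $\overline{B(y,2^i)}\setminus\Omega$ before leaving $B(y,2^{i+1})$ is the Green potential of the equilibrium measure, whose mass is $\kappa_i$. The Green function of the larger disc is bounded below on the smaller one, so this probability is at least $c\kappa_i$. By the strong Markov property, the motion from $y$ reaches $\partial B(y,2^j)$ without leaving $\Omega$ with probability at most $e^{-c\Sigma_j}$.

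On the other hand, the motion stays in $B(y,2^{j-m})$ up to time $4^j$ with probability $O(4^{-m})$. Decompose according to the least $m\ge0$ for which $\partial B(y,2^{j-m})$ is reached by time $4^j$. For any $0<c'\le\min(c/2,1/20)$, we obtain
\[
w(y,4^j)\lesssim\sum_{m\ge0}\min(e^{-c\Sigma_{j-m}},4^{-m})\le\sum_{m\ge0}e^{-c'\Sigma_j+10c'm}2^{-m}\lesssim e^{-c'\Sigma_j}.
\]
Writing $\Lambda^3=2^l$, we conclude that
\[
\sum_jw(y,4^j)\kappa_{j+l}\lesssim e^{10c'(l+1)}\sum_i\kappa_ie^{-c'\Sigma_{i+1}}\le e^{10c'(l+1)}/c' .
\]
This is $O_\eta(\Lambda^{\eta/2})$ if $c'$ is small in terms of $\eta$.

\subsection{The pointwise estimate}
By scaling we may assume that $K=1$ and $\n g_2=1$. The estimate is trivial for bounded $\Lambda$, so let $\Lambda$ be large. Put $R=\Lambda^3$, $\kappa=\kappa(y,R)$, $w=w(y,1)$ and $v(s)=e^{-isA}\wt g$. The functions $v$ and $Av$ are bounded in $L^2\cap L^\infty$, and $v$ is bounded in $H^1$.

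Let $p$ be the kernel of $e^{-A}$ with one variable at $y$. It is nonnegative, it is bounded by a Gaussian, and $\int p=w$. We have
\[
e^{-itA}g(y)=\int p\,v(t).
\]
This is $O(w)$, which proves \eqref{eq:cap} when $\kappa>\Lambda^{-\eta/2}$. So assume that $\kappa\le\Lambda^{-\eta/2}$.

Let $p_\Lambda$ be a smooth Euclidean projection of $p$ to frequencies $|\xi|\lesssim\Lambda$. Replacing $p$ by $p_\Lambda$ costs $O(\Lambda^{-1})$, because $v$ is bounded in $H^1(\R^2)$. Put $\Phi(s)=e^{is\Delta}p_\Lambda$. The dispersive estimate and nonstationary phase give, for $|s|\le2\Lambda$,
\begin{equation}\label{eq:Phi}
\n{\Phi(s)}_\infty+\Lambda^{-1}\n{\nabla\Phi(s)}_\infty\lesssim w\min(\Lambda^2,|s|^{-1}),\qquad
\n{\Phi(s)}_{H^1(\R^2\setminus B(y,R/2))}\lesssim\Lambda^{-2}.
\end{equation}
Define
\[
\mathfrak g_s(\varphi)=\int(Av(s))\varphi-\nabla v(s)\cdot\nabla\varphi .
\]
This functional is bounded on $H^1(\R^2)$ and vanishes on $H^1_0(\Omega)$. Differentiating $\int v(s)\Phi(t-s)$ in $s$, we get
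\begin{equation}\label{eq:duh}
\int p_\Lambda v(t)=\int p_\Lambda\,e^{it\Delta}\wt g-i\int_0^t\mathfrak g_s(\Phi(t-s))\,ds .
\end{equation}
The first term on the right is $O(\n{e^{it\Delta}\wt g}_4)$.

Let $\kappa<\kappa'\le2\Lambda^{-\eta/2}$, and take a competitor $\varphi$ for $\kappa$ with $\int|\nabla\varphi|^2\le\kappa'$. Put $\zeta=\min(1,(2\varphi-1)_+)$. The embedding $H^1_0(B(y,2R))\subset L^m$, with $m=m(\eta)$ large, gives
\[
|\{\zeta>0\}|\lesssim_mR^2(\kappa')^{m/2}\lesssim_\eta\Lambda^{-2}\kappa' .
\]
Since $\mathfrak g_s(\zeta^2\bar v)=0$, we have Caccioppoli's inequality
\[
\int\zeta^2|\nabla v|^2\lesssim\int\zeta^2|Av||v|+\int|v|^2|\nabla\zeta|^2\lesssim_\eta\kappa' .
\]

Let $\chi$ be a cutoff equal to one on $B(y,R/2)$ and supported in $B(y,R)$. By \eqref{eq:Phi}, $\mathfrak g_s((1-\chi)\Phi)=O(\Lambda^{-2})$. The function $(1-\zeta^2)\chi\Phi$ has compact support in $\Omega$. Therefore, by Cauchy--Schwarz and the last two displays,
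\[
|\mathfrak g_s(\chi\Phi)|=|\mathfrak g_s(\zeta^2\chi\Phi)|\lesssim_\eta\kappa'\big(\n\Phi_\infty+\Lambda^{-1}\n{\nabla\Phi}_\infty\big).
\]
Let $\kappa'\downarrow\kappa$ and use \eqref{eq:Phi}. The time integral in \eqref{eq:duh} is then $O_\eta(\Lambda^{-1}+w\kappa\log\Lambda)$, and \eqref{eq:cap} follows. \qed

\end{document}
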